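\documentclass[10pt,a4paper]{scrartcl}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand\F{\mathbb{F}}
\newcommand\HH{\mathbb{H}}
\newcommand\Ch{\mathcal{C}}
\newcommand\KM{\mathcal{G}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Iso{\mathrm{Iso}}
\newcommand\St{\mathrm{St}}
\renewcommand\phi{\varphi}
\renewcommand\labelenumi{(\roman{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Strong rigidity of lattices in hyperbolic Kac-Moody groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Mostow-Prasad rigidity for all lattices, uniform or not, in a class of complete hyperbolic Kac-Moody groups that includes type $E_{10}$ over every finite field. These lattices, and the Kac-Moody groups themselves, are also superrigid for measure equivalence.
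\end{abstract}

\section{Introduction}

Isomorphisms between split Kac-Moody groups over finite fields were classified by Caprace and M\"uhlherr \cite{CMu}, and isomorphisms between their unitary forms by Gramlich and Mars \cite{GM}. Over a large field the unitary form is a lattice in the completed Kac-Moody group \cite{GMu}. Thus \cite{GM} is a strong rigidity theorem for one particular lattice, proved by inspecting its maximal finite subgroups. The theorems of Mostow and Prasad \cite{Pr} suggest that \emph{every} lattice should determine the building.

We prove this for hyperbolic types with cusps. Call a split Kac-Moody group over $\F_q$, and its building, \emph{admissible} if its Weyl group $(W,S)$ has the following two properties.
\begin{itemize}
\item[(A1)] $S$ is the set of reflections in the facets of a Coxeter polyhedron $\Pi\subset\HH^d$ of finite volume, $d\ge3$, and some ideal vertex of $\Pi$ has irreducible stabiliser in $W$.
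\item[(A2)] The series $W(1/q):=\sum_{w\in W}q^{-\ell(w)}$ converges.
\end{itemize}

\medskip\noindent{\bf Main Result.}
{\em Let $X$ and $X'$ be the buildings of admissible Kac-Moody groups over $\F_q$ and $\F_r$, and let $\Gamma\le\Aut(X)$ and $\Gamma'\le\Aut(X')$ be arbitrary lattices. Every isomorphism $\phi:\Gamma\to\Gamma'$ of abstract groups is geometric, in the following sense.
\begin{enumerate}
\item $q=r$, and the two Coxeter diagrams are isomorphic.
\item There is a unique isomorphism of buildings $\psi:X\to X'$ with $\phi(\gamma)=\psi\gamma\psi^{-1}$ for all $\gamma\in\Gamma$.
\end{enumerate}}

Condition (A1) holds for each generalised Cartan matrix of hyperbolic type and rank at least four that has an affine submatrix, hence for each one of rank at least six. It also holds for infinitely many other diagrams, such as those of the ideal $n$-gonal prisms in $\HH^3$, $n\ge4$, with dihedral angles $\pi/3$. Condition (A2) is the condition under which the negative Borel subgroup is a lattice \cite{Re}. It holds whenever $q\ge|S|$. In type $E_{10}$, whose growth rate is $1.13\ldots$ \cite{Te}, it holds for all $q$.

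The Main Result applies in particular to the unitary lattices, the Borel lattices and their subgroups of finite index. It identifies the abstract commensurator of any lattice with its commensurator in $\Aut(X)$. We deduce it from a cocycle version, Theorem \ref{taut}, which needs no integrability hypothesis and has the following consequence.

\medskip\noindent{\bf Corollary (Measure equivalence rigidity).}
{\em Let $\KM$ be an admissible Kac-Moody group with building $X$.
\begin{enumerate}
\item Let $\Gamma\le\Aut(X)$ be a lattice. A unimodular locally compact second countable group that is measure equivalent to $\Gamma$ maps continuously, with compact kernel, onto a closed subgroup of finite covolume in $\Aut(X)$. In particular, a countable group is measure equivalent to $\Gamma$ if and only if, modulo a finite normal subgroup, it is a lattice in $\Aut(X)$.
\item A countable group is measure equivalent to $\KM$ if and only if, modulo a finite normal subgroup, it is a lattice in $\Aut(X\times X)$.
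\end{enumerate}}

Rigidity problems for lattices in buildings are collected in \cite[Section 5.2]{FHT}. For irreducible non-affine buildings the closest results are those of Bourdon \cite{Bou} and Xie \cite{Xie}, on uniform lattices in Fuchsian buildings. They use quasi-isometries, which an isomorphism of non-uniform lattices does not provide. The superrigidity theorem of Caprace and R\'emy \cite{CR} concerns $\KM$ as a lattice in a product of two buildings. Our method needs a cusp of higher rank. It says nothing about compact hyperbolic types or about diagrams outside (A1), whereas \cite{GM} treats unitary forms of all infinite types.

The framework of taut couplings is due to Furman \cite{Fu} and to Bader, Furman and Sauer \cite{BFS}. We use a boundary argument of Adams \cite{Ad} and the superrigidity theorem of Zimmer \cite{Zi}. The plan of first recognising subgroups of higher rank and then gluing them appears in Kida's work on amalgams \cite{Ki}. The new step is the gluing. We show that a coupling preserves the space of square-summable harmonic functions on chambers \emph{together with its inner product}, and we read off the gallery distance from the reproducing kernel. This space is the Steinberg representation (cf.\ \cite{Bo}, \cite{DJ}), and the approximation argument used to transport it is in the spirit of \cite{Ga}.

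\medskip
We refer to \cite{AB} for buildings and Kac-Moody groups. Section \ref{basics} fixes notation. Section \ref{cusps} deals with cusps, Section \ref{isomorphisms} contains the proof of the Main Result, and Section \ref{twin} treats the group $\KM$.

\section{Basics}\label{basics}

Let $\KM$ be an admissible Kac-Moody group over $\F_q$, with root groups $U_\beta$, and let $X$ be the positive half of its twin building. We write $\Ch$ for the set of chambers, $\delta$ for the Weyl distance and $\ell(c,e)$ for the gallery distance. Each panel has $q+1$ chambers.

Isomorphisms of buildings may permute types. The type-preserving subgroup of $\Aut(X)$ is denoted by $G$. It is locally compact and second countable, has compact open chamber stabilisers, and is strongly transitive on the complete apartment system. The image of the completion of $\KM$ is closed and cocompact in $G$. The stabiliser in $G$ of any residue is generated by compact subgroups and is therefore unimodular. Primed symbols refer to a second admissible group, defined over $\F_r$.

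\begin{defi}[Cusp]
The facets of $\Pi$ through an ideal vertex form a subset $J\subset S$, called a \emph{cusp type}. A \emph{cusp} is a residue of $X$ of such a type. It is a Euclidean building of dimension $d-1\ge2$, possibly reducible.
\end{defi}

Gluing one copy of $\Pi$ for each chamber gives a proper $\mathrm{CAT}(-1)$ space $|X|$ whose apartments are copies of $\HH^d$, cf.\ \cite[Chapter 12]{AB}. By Mostow-Prasad rigidity for $W$, every diagram automorphism comes from an isometry of $\Pi$. Hence $\Aut(X)$ acts on $|X|$ by isometries. Put $\overline X=|X|\cup\partial X$. We identify each cusp with the corresponding point of $\partial X$.

\begin{defi}[Truncated building]
Remove from $\Pi$ small disjoint open horoballs at the ideal vertices. The union of the truncated chambers is the \emph{truncated building} $X_0\subset|X|$.
\end{defi}

The space $X_0$ is a deformation retract of $|X|$, hence contractible. It is a locally finite cell complex with finitely many $G$-orbits of cells. Cell stabilisers are compact and open, and they fix their cells pointwise. The horospherical cells form a subcomplex, the disjoint union of the Euclidean realisations of the cusps.

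The $d$-cell $[c]$ of a chamber $c$ has two kinds of facets. For $s\in S$ there is a facet $F_s(c)$, shared by the chambers of the $s$-panel of $c$. For each cusp type $J$ there is a horospherical facet $F_J(c)$, which belongs to no other $d$-cell. With orientations taken from $\Pi$,
\begin{equation}\label{boundary}
\partial[c]=\sum_{s\in S}F_s(c)+\sum_J F_J(c).
\end{equation}

Let $Y$ be an irreducible factor of a cusp, of dimension at least two. It is locally finite and admits a strongly transitive group. So it is the Bruhat-Tits building of an adjoint absolutely simple group $\mathbf L$ over a local field $k$, see \cite{CM}, \cite{We}. (For an untwisted diagram, $\mathbf L$ is split and $k=\F_q((t))$.) Let $L_Y=\mathbf L(k)^+$ be the subgroup generated by the root groups of the building at infinity. This group is simple and strongly transitive, it is closed and normal in $\Aut(Y)$, and $\mathbf L(k)/L_Y$ is compact abelian.

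\begin{defi}[Coupling, cf.\ \cite{BFS}]
Let $H,H'$ be unimodular locally compact second countable groups. An \emph{$(H,H')$-coupling} is a non-zero standard measure space $\Omega$ with a measure preserving action of $H\times H'$ such that $\Omega\cong H\times Z$ as an $H$-space and $\Omega\cong H'\times Z'$ as an $H'$-space, where $Z=\Omega/H$ and $Z'=\Omega/H'$ have finite measure. The groups are \emph{measure equivalent} if a coupling exists.

If $H$ and $H'$ act on buildings $Y$ and $Y'$, we call $\Omega$ \emph{taut} if there is a measurable map $\Phi:\Omega\to\Iso(Y,Y')$ with $\Phi((h,h')\omega)=h'\Phi(\omega)h^{-1}$.
\end{defi}

From now on all maps on couplings are measurable, and identities hold almost everywhere. The following reductions are standard, cf.\ \cite[Appendix A]{BFS}.

\begin{lemma}\label{reduction}
Let each of $Y,Y'$ be an admissible building, the square of one, or an irreducible cusp. Let $L\le\Aut(Y)$ and $L'\le\Aut(Y')$ be closed, normal, strongly transitive subgroups. Suppose that every essentially free ergodic $(L,L')$-coupling is taut. Then every coupling of closed subgroups $H\le\Aut(Y)$ and $H'\le\Aut(Y')$ of finite covolume is taut, and the map $\Phi$ is unique.
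\end{lemma}
\begin{proof}
Let $\mu$ be a probability measure on $\Aut(Y)$ that is invariant under conjugation by $L$. Let $h\in L$ translate a geodesic line. By Poincar\'e recurrence, for almost every $g$ the elements $h^{-n}gh^n$ stay bounded along a sequence $n\to+\infty$. So $g$ fixes the attracting end of the line, and hence so does the whole support of $\mu$. These ends are dense in the boundary of every apartment. Thus the support of $\mu$ fixes $\partial Y$ and stabilises every apartment. By thickness it is trivial.

Two maps $\Phi_1,\Phi_2$ on an $(L,L')$-coupling give such a measure, namely the distribution of $\Phi_1^{-1}\Phi_2$ on $\Omega/L'$. Hence $\Phi_1=\Phi_2$.

By uniqueness, the maps on the ergodic components of an essentially free coupling combine to a measurable map (\cite{FMW}, \cite[Appendix A]{BFS}). A general $(L,L')$-coupling $\Omega$ becomes essentially free after multiplication by a free probability measure preserving $L\times L'$-space $Z$. Uniqueness on $\Omega\times Z\times Z$ shows that the resulting map does not depend on the coordinate in $Z$.

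Finally, induce an $(H,H')$-coupling to an $(\Aut(Y),\Aut(Y'))$-coupling. Equivariant maps on the two spaces correspond bijectively. The induced space is an $(L,L')$-coupling. Its unique map $\Phi$ is equivariant under the normaliser $\Aut(Y)\times\Aut(Y')$ of $L\times L'$.
\end{proof}

\section{On cusps}\label{cusps}

We shall recover the chambers of $X$ from its cusps. In this section we show that a coupling matches the cusps of $X$ with those of $X'$, and that it identifies the irreducible ones as buildings. The relative position of different cusps is left to the next section.

Fix an essentially free $(G,G')$-coupling $\Omega$. A \emph{field} with values in a Borel $G'$-space $V$ is a $G'$-equivariant map $\Omega\to V$. The group $G$ acts on fields, with closed stabilisers. A closed subgroup $A\le G$ is \emph{bounded} on an $A\times G'$-invariant subset of $\Omega$ if it fixes a field with values in $|X'|$ defined on that subset. It is \emph{unbounded} if this happens only on null sets.

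\begin{lemma}[cf.\ \cite{Ad}]\label{adams}
Let $A$ be unbounded. Suppose that $A$ fixes a field of probability measures on $\overline{X'}$, as it does whenever it is amenable. Then the normaliser of $A$ fixes a field of subsets of $\partial X'$ of cardinality one or two.
\end{lemma}
\begin{proof}
A non-zero finite measure on $|X'|$ has a canonical centre. Indeed, let $n$ be the least integer such that some ball of radius $n$ carries more than half of the mass, and take the circumcentre of the set of centres of such balls. So $A$ fixes no non-zero field of finite measures on $|X'|$.

Let $\mu$ be an $A$-invariant field of probability measures on $\overline{X'}$. Then $\mu$ is concentrated on $\partial X'$. Three distinct boundary points determine a point of $|X'|$, the projection of the third to the geodesic joining the first two. Hence $\mu^{\otimes3}$ gives no mass to distinct triples, and $\mu$ is supported on at most two points.

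Countable convex combinations of invariant fields are invariant. So there is one that maximises the integral over $\Omega/G'$ of the cardinality of the support. Its support contains that of every other invariant field, and is therefore fixed by the normaliser of $A$.
\end{proof}

\begin{lemma}\label{unique}
Let $A\le G$ be closed and non-compact. Then $A$ is unbounded, and every $A$-invariant field of probability measures on the set of cusps of $X'$ consists of Dirac masses. In particular $A$ fixes at most one field of cusps, and such a field is fixed by the normaliser of $A$.
\end{lemma}
\begin{proof}
Let $u$ be an $A$-invariant field with values in $|X'|$, defined on a non-null set. As $G'$ acts properly on $|X'|$, the preimage under $u$ of a large ball has finite positive measure. It is also $A$-invariant. This is impossible, since $\Omega\cong G\times Z$ and $A$ is not compact.

Two distinct cusps determine a point of $|X'|$, the midpoint of the shortest segment between their horoballs. The second claim now follows as in Lemma \ref{adams}. For the last one, average two invariant fields.
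\end{proof}

\begin{lemma}\label{conical}
Let $C\le G$ be closed and non-amenable. Then every $C$-invariant field $\xi$ of finite subsets of $\partial X'$ consists of cusps.
\end{lemma}
\begin{proof}
For $x\in|X'|$ and $c\in\Ch'$ put $b(x)(c)=\max\{0,\,2-\mathrm{dist}(x,[c])\}$. Then $b:|X'|\to\ell^1(\Ch')$ is equivariant, bounded and Lipschitz. If $\gamma$ is the ray from $x\in X_0'$ to $a\in\partial X'$, put
\[
m_n(x,a)=\int_0^n b(\gamma(t))\,dt .
\]
Suppose that $a$ is not a cusp. Then $\gamma$ does not end inside a single horoball, so it returns to $X_0'$ at arbitrarily late times. Hence $\|m_n(x,a)\|_1\to\infty$. On the other hand, two rays to $a$ converge exponentially after a shift of parameter. So $\|m_n(x,a)-m_n(y,a)\|_1$ is bounded in $n$.

Assume that the set $\Omega_0$ on which $\xi$ contains a point other than a cusp is not null. Choose any field $x$ with values in $X_0'$. For $\omega\in\Omega_0$, sum $m_n(x(\omega),a)$ over the points $a\in\xi(\omega)$ that are not cusps, normalise in $\ell^1$, and take the square root. This gives a unit vector $v_n(\omega)\in\ell^2(\Ch')$. Put $v_n=0$ outside $\Omega_0$.

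By the two estimates above, $\|v_n(h\omega)-v_n(\omega)\|_2\to0$ for each $h\in C$. Evaluation at a fixed chamber embeds the Hilbert space of square-integrable $\ell^2(\Ch')$-valued fields in $L^2(\Omega)$, equivariantly and isometrically up to a constant. By dominated convergence on $\Omega/G'$, the $v_n$ yield almost invariant vectors for $C$ in $L^2(\Omega)$. This is a multiple of the regular representation of $C$. Hence $C$ is amenable, a contradiction.
\end{proof}

\begin{prop}\label{matching}
There is a $G\times G'$-equivariant family $(\zeta_\omega)_{\omega\in\Omega}$ of bijections from the set of cusps of $X$ to the set of cusps of $X'$.
\end{prop}
\begin{proof}
Let $R$ be a cusp of type $J$, with stabiliser $P\le G$. We first show that $P$ fixes a field of cusps. We may assume that $R$ contains the fundamental chamber. Let $\Sigma$ be the intersection of $R$ with the fundamental apartment, viewed as a Euclidean space.

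The torus of $\KM$ is finite. So some subgroup of finite index in the translation group of $W_J$ lifts to a discrete subgroup $\Lambda\cong\mathbb Z^{d-1}$ of $P$ that permutes the root groups. For a wall $\eta$ of $\Sigma$, let $C_\eta$ be the closed subgroup generated by the $U_\beta$, where $\beta$ runs through the roots of $\Sigma$ with wall parallel to $\eta$. Let $\Lambda_\eta$ be the centraliser of $C_\eta$ in $\Lambda$. The elements of $\Lambda$ that translate along $\eta$ form a group of rank $d-2\ge1$. They normalise each of these groups $U_\beta$, which have order $q$. Their $q!$-th powers lie in $\Lambda_\eta$, so $\Lambda_\eta$ is infinite.

The parallel set of $\eta$ in $R$ is the product of $\eta$ with a locally finite tree. The group $C_\eta$ acts on this tree, and $\Sigma$ gives a line in it. The group contains reflections of this line in two different points, as well as elements that do not preserve the line. So it fixes no point, no end and no pair of ends. Hence $C_\eta$ is not amenable.

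Fix $\eta$. By Lemmas \ref{adams} and \ref{unique}, the normaliser of $\Lambda_\eta$ fixes a field $\xi$ of non-empty finite subsets of $\partial X'$. This normaliser contains $C_\eta$ and $\Lambda$. By Lemmas \ref{conical} and \ref{unique}, $\xi$ is a field of single cusps.

For any wall $\eta_1$ of $\Sigma$, the field $\xi$ is fixed by $\Lambda_{\eta_1}$, hence by $C_{\eta_1}$ (Lemma \ref{unique}). So it is fixed by the closed group $M$ generated by all root groups of $\Sigma$. This group is unimodular and chamber-transitive on $R$. Thus $P/M$ carries an invariant probability measure. Averaging the translates of $\xi$ gives a $P$-invariant field of probability measures on cusps. By Lemma \ref{unique} it is a field of cusps.

Denote the unique $P$-invariant field of cusps by $\omega\mapsto\zeta_\omega(R)$. By uniqueness, $\zeta$ is $G\times G'$-equivariant. Exchanging the two buildings gives $\zeta'$. The map $\omega\mapsto\zeta'_\omega\zeta_\omega(R)$ is $G'$-invariant and $P$-equivariant. So it pushes the measure of $\Omega/G'$ to a finite $P$-invariant measure on the countable set of cusps of $X$. The only cusp with finite $P$-orbit is $R$, because two distinct cusps have compact common stabiliser. Hence $\zeta'_\omega\zeta_\omega$ is the identity. By symmetry, so is $\zeta_\omega\zeta'_\omega$.
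\end{proof}

The next result is the analogue for local fields of the tautness theorem of \cite{Fu}. We need three facts about the groups $L_Y=\mathbf L(k)^+$ of Section \ref{basics}.
\begin{itemize}
\item[(F1)] Let $L_Y$ act ergodically on a probability space, preserving the measure, and let $\mathbf L'$ be an adjoint simple group over a local field $k'$. Then a cocycle with values in $\mathbf L'(k')$ is cohomologous to a continuous homomorphism, unless it is cohomologous to a cocycle into a bounded subgroup or a proper algebraic subgroup. This is Zimmer's theorem \cite[Theorem 5.2.5]{Zi}. For arbitrary characteristic see \cite[Theorem 1.3]{BF} and the remarks following it.
\item[(F2)] Over such an action, every cocycle into the automorphism group of a locally finite tree is cohomologous to one into a compact subgroup, because $L_Y$ has property (T) \cite{AS}.
\item[(F3)] A closed subgroup of finite covolume in $\mathbf L(k)$ is Zariski dense. If it is not discrete, it contains $\mathbf L(k)^+$. See \cite[Chapter II, \S\S4--5]{Ma}.
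\end{itemize}

\begin{prop}\label{euclid}
Let $R$ be an irreducible cusp of $X$ and let $R'$ be a cusp of $X'$. Suppose that there is a coupling of closed type-preserving subgroups of finite covolume in $\Aut(R)$ and $\Aut(R')$. Then $R'$ is irreducible, and the coupling is taut with a unique map $\Phi$.
\end{prop}
\begin{proof}
Let $R'=Y_1\times\dots\times Y_m$ be the decomposition into irreducible factors. If $\dim Y_i\ge2$, put $L_i=L_{Y_i}$ and $\hat L_i=\mathbf L_i(k_i)$. If $Y_i$ is a tree, let $L_i=\hat L_i$ be its type-preserving automorphism group. Put $L=L_R$ and $L'=\prod L_i$.

Inducing, restricting and passing to an ergodic component produces an ergodic $(L,L')$-coupling. By Lemma \ref{reduction} it suffices to show that any such coupling $\Omega_1$ forces $m=1$ and is taut. Let $\alpha:L\times\Omega_1/L'\to L'$ be its cocycle.

Suppose that the projection of $\alpha$ to a subproduct $\hat L_I=\prod_{i\in I}\hat L_i$ is cohomologous to a cocycle into a closed subgroup $M$. Then there is an $L$-invariant, $L'$-equivariant map $\Omega_1\to\hat L_I/M$. It pushes the finite measure of $\Omega_1/L$ to an $L'$-invariant measure. As $L_i$ is normal and cocompact in $\hat L_i$, the subgroup $M$ has finite covolume in $\hat L_I$.

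By (F2) it follows that no $Y_i$ is a tree. By (F1) and (F3), the $i$-th component of $\alpha$ is cohomologous to a non-trivial continuous homomorphism $\rho_i:L\to\hat L_i$. Since $L$ is simple, $\rho_i$ is injective with image in $L_i$. The image is closed by the Howe-Moore theorem, and it has finite covolume by the previous paragraph. By (F3), $\rho_i:L\to L_i$ is an isomorphism of topological groups.

If $m\ge2$, then $(\rho_1,\rho_2)(L)$ would have finite covolume in $\hat L_1\times\hat L_2$. This is false for the graph of an isomorphism between non-compact groups. So $m=1$.

Let $p$ be the residue characteristic. The vertices of $R$ correspond to the maximal compact subgroups of $L$ and the chambers to the maximal pro-$p$ subgroups, incidence being inclusion. The same holds for $R'$. So $\rho_1$ is induced by an isomorphism $\psi:R\to R'$. Since $\alpha$ is cohomologous to $\rho_1$, there is a map $u:\Omega_1\to\hat L_1$ with $u((g,g')\omega)=g'u(\omega)\rho_1(g)^{-1}$. Take $\Phi(\omega)=u(\omega)\psi$.
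\end{proof}

\begin{cor}\label{iota}
The bijections $\zeta_\omega$ match irreducible cusps with irreducible cusps. There is a $G\times G'$-equivariant family of isomorphisms $\iota_\omega:R\to\zeta_\omega(R)$, where $R$ runs through the irreducible cusps. In particular $q=r$ and $d=d'$.
\end{cor}
\begin{proof}
Let $R$ and $R'$ be cusps, with stabilisers $P$ and $P'$. These groups are open. Hence the set
\[
\{\omega\mid\zeta_\omega(R)=R'\}=\{\omega\mid\zeta'_\omega(R')=R\}
\]
is either null or a $(P,P')$-coupling. In the second case, divide by the compact kernels of the actions on $R$ and $R'$. As $\Omega$ is essentially free, the quotient is a coupling of closed subgroups of finite covolume in $\Aut(R)$ and $\Aut(R')$. If either cusp is irreducible, Proposition \ref{euclid} applies. The uniqueness of $\Phi$ gives the equivariance. By (A1) an irreducible cusp exists. Its panels have $q+1$ chambers and its dimension is $d-1$.
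\end{proof}

\section{Isomorphisms}\label{isomorphisms}

We keep the coupling $\Omega$. A function on $\Ch$ is \emph{harmonic} if its sum over every panel is zero. By (\ref{boundary}), $z$ is harmonic if and only if the possibly infinite chain $\sum z(c)[c]$ has horospherical boundary. Let $\St\le\ell^2(\Ch)$ be the closed subspace of harmonic functions.

\begin{lemma}\label{kernel}
The orthogonal projection onto $\St$ has the matrix entries $W(1/q)^{-1}(-1/q)^{\ell(c,e)}$.
\end{lemma}
\begin{proof}
Put $\kappa_c(e)=(-1/q)^{\ell(c,e)}$. Each panel has one chamber nearest to $c$ and $q$ chambers one step further, so $\kappa_c$ is harmonic. There are $q^{\ell(w)}$ chambers at Weyl distance $w$ from $c$. Hence $\|\kappa_c\|^2=W(1/q)$, which is finite by (A2). For harmonic $z$, induction on $\ell(w)$ gives
\[
\sum_{\delta(c,e)=w}z(e)=(-1)^{\ell(w)}z(c).
\]
Therefore $\langle z,\kappa_c\rangle=W(1/q)\,z(c)$ for all $z\in\St$.
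\end{proof}

\begin{lemma}\label{chain}
There is a $G\times G'$-equivariant family of chain maps $f_\omega:C_*(X_0;\mathbb Z)\to C_*(X'_0;\mathbb Z)$ that carries the chains of each cusp $R$ to chains of $\zeta_\omega(R)$ and is induced by $\iota_\omega$ on irreducible cusps.
\end{lemma}
\begin{proof}
We define $f_\omega$ on the cells outside the irreducible cusps by induction on dimension, one $G$-orbit at a time. Let $\sigma$ be such a cell. Its stabiliser $G_\sigma$ is compact and acts freely on $\Omega/G'$. So $G_\sigma\times G'$ has a measurable fundamental domain in $\Omega$.

For $\omega$ in this domain, let $f_\omega(\sigma)$ be a vertex if $\sigma$ is a vertex, and a chain with boundary $f_\omega(\partial\sigma)$ otherwise. If $\sigma$ lies in a cusp $R$, take it inside $\zeta_\omega(R)$. This is possible because $X_0'$ and its cusps are contractible. Taking the first possible chain in a fixed enumeration makes the choice measurable. Now extend by equivariance.
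\end{proof}

Let $\mathcal F$ be the set of facets $F_J(c)$ with $J$ an irreducible cusp type, and let $m\ge1$ be the number of such types. Define
\[
j:\St\to\ell^2(\mathcal F),\qquad (jz)(F_J(c))=z(c).
\]
The isomorphisms $\iota_\omega$ give a bijection $\mathcal F\to\mathcal F'$. Together with the orientation signs, it defines a signed permutation matrix $u_\omega:\ell^2(\mathcal F)\to\ell^2(\mathcal F')$. The following is the central step. Note that we have no bound on the size of the chains $f_\omega(\sigma)$.

\begin{prop}\label{steinberg}
For almost every $\omega$ we have $u_\omega(j\St)=j'\St'$.
\end{prop}
\begin{proof}
Call a cell $\sigma$ \emph{$n$-good} at $\omega$ if $f_\omega(\sigma)$ involves at most $n$ cells. Call a chamber $c$ $n$-good if $[c]$ and all its facets are.

We first claim that, almost surely, each cell $\sigma'$ of $X_0'$ occurs in $f_\omega(\sigma)$ for only finitely many $n$-good cells $\sigma$. Fix $\sigma$ and $\sigma'$. Let $E$ be the set of $\omega$ at which $\sigma$ is $n$-good and $\sigma'$ occurs in $f_\omega(\sigma)$. Integrating first over $G'$-orbits gives
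\[
\mathrm{vol}(E)\le n\,\mathrm{vol}(G'_{\sigma'})\,\mathrm{vol}(\Omega/G')<\infty .
\]
Integrating first over $G$-orbits gives $\mathrm{vol}(E)=\mathrm{vol}(G_\sigma)\int_{\Omega/G}N$, where $N(\omega)$ counts the $n$-good cells in $G\sigma$ whose image involves $\sigma'$. So $N$ is finite almost everywhere. There are finitely many orbits of cells, and the claim follows.

Let $z\in\St$ be supported on $n$-good chambers. By the claim and local finiteness, the chain $z'=\sum_c z(c)f_\omega[c]$ is well defined, and every coefficient in the following identity is a finite sum:
\[
\partial z'=\sum_c z(c)\,f_\omega(\partial[c])=\sum_{c}\sum_J z(c)\,f_\omega(F_J(c)).
\]
The facets $F_s(c)$ have cancelled because $z$ is harmonic. The right hand side is horospherical, so $z'$ is harmonic.

Now compare the coefficients of a facet $F_{J'}(c')\in\mathcal F'$. On the left the coefficient is $z'(c')$, by (\ref{boundary}). On the right only one cusp contributes, because $\zeta_\omega$ is bijective, and on that cusp $f_\omega$ is induced by $\iota_\omega$. So the coefficient is $(u_\omega jz)(F_{J'}(c'))$. It follows that $z'$ is square-summable and that
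\begin{equation}\label{transport}
u_\omega jz=j'z'\in j'\St'.
\end{equation}

It remains to see that these functions $z$, for varying $n$, are dense in $\St$. Let $\mathcal M$ be the von Neumann algebra of bounded measurable families $(T_\omega)$ of operators on $\ell^2(\Ch)$ with $T_{(g,g')\omega}=gT_\omega g^{-1}$. Fix a chamber $c$. Since $G$ is unimodular and chamber-transitive,
\[
\mathrm{tr}(T)=\int_{\Omega/G'}\langle T_\omega1_c,1_c\rangle\,d\omega
\]
is a faithful normal finite trace on $\mathcal M$.

Let $Q\in\mathcal M$ be the projection onto $\St$, and let $D_n\in\mathcal M$ be the projection onto the functions supported on $n$-good chambers. Each chamber is $n$-good for large $n$, so $\mathrm{tr}(1-D_n)\to0$. By Kaplansky's formula,
\[
\mathrm{tr}(Q-Q\wedge D_n)=\mathrm{tr}(Q\vee D_n-D_n)\le\mathrm{tr}(1-D_n)\to0 .
\]
Hence $Q\wedge D_n$ increases to $Q$ at almost every $\omega$, which is the required density.

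By (\ref{transport}) and continuity, $u_\omega(j\St)\subseteq j'\St'$. The same argument applied to $\zeta_\omega^{-1}$ and $\iota_\omega^{-1}$ gives the opposite inclusion.
\end{proof}

\begin{lemma}\label{distance}
A bijection $\Ch\to\Ch'$ that preserves the gallery distance is an isomorphism of buildings.
\end{lemma}
\begin{proof}
The panels are the maximal sets of pairwise adjacent chambers. So they are preserved, and each chamber $c$ gives a bijection $\pi_c:S\to S'$. We have to show that $\pi_c$ is a diagram isomorphism independent of $c$.

Let $s\neq t$, and let $c_s$ and $c_t$ be an $s$-neighbour and a $t$-neighbour of $c$. A chamber $e$ with
\[
\ell(e,c_s)=\ell(e,c_t)=\ell(e,c)-1
\]
exists if and only if the order $m_{st}$ of $st$ is finite. In that case the least possible value of $\ell(e,c)$ is $m_{st}$. For such a nearest $e$, the two minimal galleries from $c$ to $e$ form an apartment of the $\{s,t\}$-residue.

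This description involves only the gallery distance. So $\pi_c$ is a diagram isomorphism, and $\pi_{c_s}$ agrees with $\pi_c$ on $s$ and on all $t$ with $m_{st}<\infty$. Therefore $\pi_c^{-1}\pi_{c_s}$ comes from an isometry of $\Pi$ that preserves the facet $s$ and every facet adjacent to it. This isometry fixes all finite and ideal vertices of the facet $s$, so it is the identity. As $X$ is connected, $\pi_c$ does not depend on $c$.
\end{proof}

\begin{thm}\label{taut}
Let $X$ and $X'$ be admissible, and let $H\le\Aut(X)$ and $H'\le\Aut(X')$ be closed subgroups of finite covolume. Then every $(H,H')$-coupling admits a unique equivariant map to $\Iso(X,X')$.
\end{thm}
\begin{proof}
By Lemma \ref{reduction} it suffices to show that our $(G,G')$-coupling $\Omega$ is taut. By Lemma \ref{kernel}, the orthogonal projection of $\ell^2(\mathcal F)$ onto $j\St$ has the entry
\[
\frac{(-1/q)^{\ell(c,e)}}{m\,W(1/q)}\qquad\text{at}\quad\bigl(F_I(c),F_J(e)\bigr).
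\]
By Proposition \ref{steinberg}, the signed permutation matrix $u_\omega$ conjugates this projection to the one for $X'$. So it preserves the absolute values of the entries. The diagonal entries show that the two denominators agree, and $q=r$ by Corollary \ref{iota}. Hence
\[
\ell(c,e)=\ell(c',e')\quad\text{whenever $\iota_\omega$ maps $F_I(c)$ to $F_{I'}(c')$ and $F_J(e)$ to $F_{J'}(e')$.}
\]
The case $c=e$ shows that $c'$ depends only on $c$, and not on $I$. We obtain a bijection $\Phi(\omega):c\mapsto c'$ that preserves the gallery distance. By Lemma \ref{distance} it is an isomorphism. It is measurable and equivariant because $\iota_\omega$ is.
\end{proof}

\begin{proof}[Proof of the Main Result]
Let $\Gamma\times\Gamma'$ act on the set $\Gamma'$ by $(\gamma,\gamma')x=\gamma'x\,\phi(\gamma)^{-1}$. With the counting measure this is a coupling. Through $\psi=\Phi(1)$, equivariant maps $\Phi:\Gamma'\to\Iso(X,X')$ correspond bijectively to isomorphisms $\psi$ with $\phi(\gamma)\psi\gamma^{-1}=\psi$ for all $\gamma\in\Gamma$. So Theorem \ref{taut} gives (ii), and (i) follows.
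\end{proof}

\begin{proof}[Proof of part (i) of the Corollary]
We use the reconstruction theorem of \cite[Section 2]{BFS}. Let $H$ be a unimodular locally compact second countable group such that every $(H,H)$-coupling has a unique equivariant map to $H$. The theorem says that every such group measure equivalent to $H$ maps continuously, with compact kernel, onto a closed subgroup of finite covolume in $H$.

By Theorem \ref{taut} this applies to $H=\Aut(X)$, which is measure equivalent to $\Gamma$. Conversely, a countable group that is a lattice in $\Aut(X)$ modulo a finite normal subgroup is measure equivalent to $\Aut(X)$, hence to $\Gamma$.
\end{proof}

\section{Twin building lattices}\label{twin}

The two halves of the twin building of $\KM$ are isomorphic. By (A2) and \cite{Re}, the group $\KM$ is, modulo a finite normal subgroup, a lattice in $\Aut(X\times X)$. To treat it, we split couplings of products in the manner of Monod and Shalom \cite{MS}.

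\begin{prop}\label{product}
Let $X_1,X_2,X_1',X_2'$ be copies of $X$, with type-preserving groups $G_1,G_2,G_1',G_2'$. Then every ergodic $(G_1\times G_2,\,G_1'\times G_2')$-coupling $\Omega$ is taut.
\end{prop}
\begin{proof}
Fields are now equivariant under $G_1'\times G_2'$, which acts on $X_i'$ through its $i$-th factor. We say ``bounded in $X_i'$'' accordingly, and use the same terms with the two sides exchanged. Lemma \ref{adams} and its proof remain valid in this setting, also on invariant subsets of $\Omega$. Note that $G$ preserves no probability measure on $\overline X$, since it contains hyperbolic isometries with disjoint pairs of ends.

Let $A\le G_1$ be discrete and infinite cyclic. As in Lemma \ref{unique}, there is no non-null set on which $A$ is bounded in both $X_1'$ and $X_2'$. So for some $i$ it is unbounded in $X_i'$ on a non-null $G_2$-invariant set. By Lemma \ref{adams}, $G_2$ fixes a field of probability measures on $\overline{X_i'}$ on that set. By ergodicity it fixes such a field on all of $\Omega$.

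Suppose that $G_2$ were unbounded in $X_i'$. Then Lemma \ref{adams} would give a field of finite subsets of $\partial X_i'$ fixed by $G_1\times G_2$, and hence a $G_i'$-invariant probability measure on $\partial X_i'$. So $G_2$ is bounded in $X_i'$ on a non-null set, and by ergodicity on all of $\Omega$. By symmetry, each of the four groups is bounded in one of the two buildings of the other side.

Next we show that if $G_j$ is bounded in $X_i'$, then $G'_{3-i}$ is not bounded in $X_j$. Otherwise let $u:\Omega\to|X_i'|$ and $v:\Omega\to|X_j|$ be the corresponding fields. For a large ball $B$, the set $u^{-1}(B)/G'_{3-i}$ carries a finite non-zero $G_j$-invariant measure. Its image under $v$ would be a finite $G_j$-invariant measure on $|X_j|$, which is impossible.

Number the primed factors so that $G_2$ is bounded in $X_1'$. The last two paragraphs show successively that $G_2'$ is bounded in $X_1$, that $G_1$ is bounded in $X_2'$, and that $G_1'$ is bounded in $X_2$.

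Let $\bar\Omega$ be the factor of $\Omega$ given by the $G_2\times G_2'$-invariant sets. Since $G_2$ is bounded in $X_1'$, the measure of $\Omega/G_2'$ descends to a $\sigma$-finite measure on $\bar\Omega$, for which $G_1'$ acts properly with finite covolume. In the same way $\Omega/G_2$ gives a measure for which $G_1$ does so. The two measures are equivalent and $G_1\times G_1'$-invariant, hence proportional by ergodicity.

Thus $\bar\Omega$ becomes a $(G_1,G_1')$-coupling after multiplication by a free probability measure preserving action. By Theorem \ref{taut} this coupling has a unique equivariant map to $\Iso(X_1,X_1')$. As in Lemma \ref{reduction}, the map descends to $\bar\Omega$. The same holds for the second factors, and the product of the two maps shows that $\Omega$ is taut.
\end{proof}

\begin{proof}[Proof of part (ii) of the Corollary]
By Proposition \ref{product} and Lemma \ref{reduction}, every self-coupling of $\Aut(X\times X)$ has a unique equivariant map to that group. Now argue as for part (i).
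\end{proof}

\end{document}
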